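\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wh}{wh}
\DeclareMathOperator{\bc}{bc}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hG}{\widehat G}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hl}{\widehat{\mathfrak l}}
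\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\sn}{\mathsf n}
\newcommand{\sS}{\mathsf S}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Hitchin fibrations and Kottwitz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to every discrete L-parameter of a quasi-split reductive group over a $p$-adic field a stable packet of discrete series, indexed by the irreducible representations of its centralizer. There is no assumption on $p$, on the group or on the monodromy. We prove the Kottwitz conjecture for these packets with the action of the Weil group, up to a non-elliptic error term which vanishes for cuspidal parameters. In particular, the Fargues--Scholze correspondence is surjective. The proof is by descent along solvable extensions. It rests on a comparison of two Hitchin fibrations over the Fargues--Fontaine curve.
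\end{abstract}

\section*{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field $F$. The Kottwitz conjecture describes, in terms of L-packets, the part of the cohomology of a basic moduli space of local shtukas cut out by a discrete series (\cite[Conjecture 7.4]{RV}). Imai \cite{Ima} treats cases for inner forms of $\GL_2$ and $\GL_3$, and shows that a parabolically induced error term appears when the parameter has monodromy. Hansen--Kaletha--Weinstein \cite{HKW} prove the conjecture with such an error term and without the Weil group, assuming the refined local Langlands correspondence.

The action of the Weil group is understood mainly for groups for which the correspondence of Fargues--Scholze \cite{FS} has been compared with one obtained by global methods; see \cite{DHKZ} and its references. For tame groups with $p$ prime to the order of the Weyl group, there are explicit constructions (\emph{cf.}\ \cite{Tame}), and Cotner--Feng \cite{CF} show that every irreducible parameter agrees on inertia with a Fargues--Scholze parameter. For a general group, the packets in the statement of the conjecture have first to be constructed.

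Assume that $G$ is quasi-split, and fix a Whittaker datum. Let $\varphi\colon W_F\times\SL_2\to{}^LG$ be a discrete parameter, with semisimplification $\varphi^{\rm ss}$ and centralizer $S_\varphi\subset\hG$. An irreducible algebraic representation $\rho$ of $S_\varphi$ determines a basic element $b_\rho\in B(G)$ through its restriction to $Z(\hG)^{W_F}$.

\begin{thmi}[Theorem \ref{thm:packet}]\label{thmi:packet}
There is a canonical injection $\rho\mapsto(b_\rho,\pi_\rho)$ on $\Irr(S_\varphi)$, where $\pi_\rho$ is a discrete series of $G_{b_\rho}(F)$, with the following properties.
\begin{enumerate}
\item The Fargues--Scholze parameter of $\pi_\rho$ is $\varphi^{\rm ss}$.
\item For every basic $b$, the character $\sum_{b_\rho=b}\dim\rho\cdot\Theta_{\pi_\rho}$ is stable.
\item If formal degrees are normalized to be $1$ for the Steinberg representations, then $d(\pi_\rho)=\dim\rho\cdot d(\pi_1)$.
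\item If $\varphi$ is trivial on $\SL_2$, then $\pi_1$ is the only generic representation with Fargues--Scholze parameter $\varphi$.
\end{enumerate}
In particular, every semisimple parameter of $G$ is the Fargues--Scholze parameter of an irreducible representation of $G(F)$.
\end{thmi}

We use the notation $H^\bullet_{\rm c}(\Sht^\mu_{b,b'})[\pi]$ of \cite{Ima} for the class of $R\Hom_{G_b(F)}(R\Gamma_{\rm c}(\Sht^\mu_{b,b'}),\pi)$.

\begin{thmi}[Theorem \ref{thm:Kot}]\label{thmi:Kot}
Let $\mu$ be any cocharacter, let $b=b_\rho$ and let $b'$ be basic. Then
\[
 H^\bullet_{\rm c}(\Sht^\mu_{b,b'})[\pi_\rho]=\sum_{b_{\rho'}=b'}\pi_{\rho'}\boxtimes\Hom_{S_\varphi}\bigl(\rho',\rho\otimes(r_\mu\circ\varphi)\bigr)+\mathrm{err},
\]
where $\mathrm{err}$ has trace $0$ at $(g,w)$ for every regular elliptic $g$ and every $w$ in the Weil group of the reflex field. If $\varphi$ is trivial on $\SL_2$, then $\mathrm{err}=0$, and the equality comes from an isomorphism with the total cohomology.
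\end{thmi}

Theorem \ref{thmi:packet} gives the direction from parameters to representations in the local Langlands correspondence. We do not prove that every discrete series lies in one of these packets, not even every discrete series with parameter $\varphi^{\rm ss}$. Nor do we prove the endoscopic character identities.

The main geometric input is a refinement of the following statement. Here $n$ is an integer which depends only on the root system of $G$.

\begin{thmi}[Theorem \ref{thm:bc}]\label{thmi:bc}
Let $G$ be semisimple and simply connected. Let $E/F$ be a cyclic extension, possibly wildly ramified, cut out by a character divisible by $n^2$. The base change of a stable elliptic virtual character with Fargues--Scholze parameter $\lambda$ is a combination of twisted characters with parameter $\lambda|_{W_E}$.
\end{thmi}

The trace of a Hecke operator on $\Bun_G$ is the cohomology of a multiplicative Hitchin space. The twisted trace for $G_E$ is the cohomology of a twist of that space by a torsion gerbe. We show that the stable part of the cohomology does not see this twist.

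To deduce Theorem \ref{thmi:packet}, we attach to $\varphi$ an integer $m(\varphi)$, which is $1$ exactly when the packet has the required form. It is computed by the norm of a Whittaker functional on stable characters, so Theorem \ref{thmi:bc} allows us to compute it over $E$. The centralizer of $\varphi|_{W_E}$ has a torus as identity component, and this makes an induction possible.

Descent along solvable extensions goes back to Henniart \cite{Hen} for $\GL_n$. The Hitchin interpretation of traces follows \cite{FN} and \cite{GKRV}. The use of the regular centralizer and of homotopy invariance is due to Ng\^o \cite{Ngo}, and Lemma \ref{lem:Hecke} is a variant of a theorem of Yun \cite{Yun}. The class in \S\ref{sec:At} is the degree $2$ generator of derived geometric Satake \cite{BF}. The idea that it gives connections on the stack of parameters comes from the geometric Langlands program \cite{GLC}.

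In \S\ref{sec:sh}, we localize sheaves on $\Bun_G$ at a parameter with monodromy. In \S\ref{sec:At}, we show that the discrete series which we need survive this localization. In \S\ref{sec:tr}, we introduce twisted excursion operators. In \S\ref{sec:Hit}, we compare the Hitchin fibrations. In \S\ref{sec:ind}, we carry out the descent. In \S\ref{sec:Kot}, we prove Theorems \ref{thmi:packet} and \ref{thmi:Kot}.

\subsection*{Notation}
We put $W=W_F$ and $k=\overline{\bQ}_\ell$ with $\ell\ne p$, and identify $k$ with $\mathbb C$. The group $G$ is quasi-split and has a Whittaker datum. We put $D(G)=D(\Bun_G,k)$, in the six functor formalism of \cite{Sch} used in \cite{HHS}. The Satake sheaves are $\IC_V$, the Hecke operators are $T_V$, and the strata are $i_b\colon\Bun_G^b\to\Bun_G$. We write $K*A$ for the spectral action of $K\in\QCoh(\Par_G)$, where $\Par_G=[Z^1/\hG]$.

The \emph{parameter} of a representation is its Fargues--Scholze parameter. It is independent of $\ell$ by \cite[Theorem 1.1]{Sch}. Discrete series are essentially square integrable, and elliptic elements are strongly regular. Normalized induction and Jacquet functors are $i_P$ and $r_P$.

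\section{Sheaves with a given parameter}\label{sec:sh}

For a semisimple parameter $\lambda$, let $D(G)_\lambda$ be generated under colimits by the $i_{b!}\tau$, with $\tau$ irreducible, which have parameter $\lambda$. Vector bundles on the completion $\Par_\lambda$ of $\Par_G$ along the fiber over $\lambda$ act on $D(G)_\lambda$.

\subsection{Eisenstein series}
Let $P$ be a parabolic subgroup with Levi quotient $M$. We use the following properties of the normalized functor $\Eis_P=\Eis_{P!}\colon D(M)\to D(G)$ from \cite{HHS}.
\begin{itemize}
\item It is transitive and compatible with parameters. It preserves compact objects, and ULA objects supported on finitely many components.
\item Between basic strata it is parabolic induction.
\item For non-basic $b$, the renormalized left adjoints of $i_b^*$ and $i_b^!$ are the restrictions of $\Eis_P$ to a basic stratum, for the two opposite parabolic subgroups attached to $b$.
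\end{itemize}
For $V\in\Rep(({}^LG)^I)$, let $V^{(\nu)}$ be the part of $V|_{\widehat M^I}$ which changes the degree of an $M$-bundle by $\nu$.

\begin{lem}\label{lem:fil}
The object $T_V\Eis_P(A)$ has a finite $W^I$-equivariant filtration, functorial in $I$, $V$ and $A$, with graded pieces $\Eis_P(T_{V^{(\nu)}}A)$. The pieces for which $\nu$ is more destabilizing are the quotients.
\end{lem}
\begin{proof}
The object is a pushforward from the stack of $P$-bundles with a modification of the induced $G$-bundle. The modified bundle inherits a $P$-reduction. We stratify by its degree, which becomes more destabilizing under specialization. A stratum maps to the fiber product of $\Bun_P$ with the Hecke stack of $M$, and the fibers are semi-infinite orbits. The pushforward of $\IC_V$ is its constant term. By \cite[VI.7, VI.9]{FS} this is $\IC_{V^{(\nu)}}$, up to the shift and twist absorbed in the normalization of $\Eis_P$.
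\end{proof}

\subsection{Inverting the monodromy}
On $\Par_\lambda$ we have a grading $\hg=\bigoplus_{j\in\mathbb R}\hg_j$ by Frobenius weights, and the monodromy $N$ has degree $-2$. A point is \emph{pure} if the weights are integers and $N^j\colon\hg_j\to\hg_{-j}$ is bijective for all $j>0$. Discrete parameters are pure. A Frobenius semisimple pure parameter $x$ is determined by $\lambda$, and is a smooth point of $\Par_G$.

We call such an $x$ \emph{regular} if $S_x^0$ is a torus. Then the pure locus of $\Par_\lambda$ is $[\widehat\fa/S_x]$, where $\fa=\operatorname{Lie}S_x$ and the completion $\widehat\fa$ parametrizes unramified twists of $x$.

Let $P$ be maximal and let $\lambda_M$ be a lift of $\lambda$. We write $\nu>0$ for the destabilizing degrees and put
\[
 \epsilon(P,\lambda_M)=\sum_{\nu>0}\nu\cdot(\text{sum of the weights on }\hg^{(\nu)}).
\]
This is a multiple of the central exponent of a representation $\tau$ with parameter $\lambda_M$. By Casselman's criterion, $\pi$ is a discrete series (resp.\ essentially tempered) if and only if $\epsilon>0$ (resp.\ $\epsilon\ge0$) whenever $\Hom(i_P\tau,\pi)\neq0$. The sign can be checked on the pushforward of the constant sheaf from $\Bun_B$ for $\GL_2$. Its stalk has the Steinberg representation as a quotient, and the quotient in Lemma \ref{lem:fil} comes from $H^2_{\rm c}(\mathbb A^1)$.

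We put $V_0=\bigotimes_{j\ge1}\bigwedge^{\dim\hg_{\ge j/t}}\hg$, where $t=1$ if the weights are integers and $t$ is large otherwise. The parts of highest and of lowest weight in $V_0$ are mutually inverse line bundles on $\Par_\lambda$. Let $\cL$ be the square of the latter. If the weights are integers, a power of $N$ maps the former to the latter, and defines
\[
 \sn\colon\cO\longrightarrow\cL .
\]
Up to a constant, $\sn=\prod_{j\geq1}\det(e^N\colon\hg_{\ge j}\to\hg/\hg_{>-j})$. Decomposing $\hg$ into graded Jordan blocks, we see that $\sn$ is non-zero exactly at the pure points. For $A\in D(G)_\lambda$, we put $A^+=\varinjlim_{\sn}\cL^j*A$. For a representation $\pi$ on a basic stratum, we put $\pi^+=(i_{b!}\pi)^+$.

\begin{lem}\label{lem:dyn}
Let $P$ be maximal, let $A\in D(M)_{\lambda_M}$ be compact, and put $\epsilon=\epsilon(P,\lambda_M)$.
\begin{enumerate}
\item If $\epsilon<0$, then $\cL^j*\Eis_P(A)$ vanishes on the semistable locus for large $j$.
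\item Assume that the weights are integers. Then $\sn$ acts on $\Eis_P(A)$ by zero if $\epsilon<0$, and through its restriction to $\Par_M$ if $\epsilon=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Each of the two extreme lines lies in a single graded piece of Lemma \ref{lem:fil}. The degree of the highest one is $\epsilon$ if the weights are integers, and is $t\epsilon+O(1)$ otherwise.

Let $\epsilon<0$. Then $\cL$ moves the degree in the destabilizing direction, which gives the first claim. Also $\sn$ is a filtered map from a subobject to a quotient, so it vanishes. If $\epsilon=0$, the two lines lie in the same graded piece.
\end{proof}

\begin{prop}\label{prop:L2}
Let $\varphi$ be discrete with $\lambda=\varphi^{\rm ss}$. Let $D_\varphi\subset D(G)_\lambda$ consist of the objects on which $\sn$ is invertible. Restriction to the semistable locus is fully faithful on $D_\varphi$. Its image is generated by the discrete series $\pi$ with $\pi^+\ne0$. For such a $\pi$, the sheaf $\pi^+$ is ULA and restricts to $\pi$.
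\end{prop}
\begin{proof}
No pure point over $\lambda$ factors through a proper Levi subgroup. Hence $\sn$ is nilpotent on $\Eis_P(A)$ in Lemma \ref{lem:dyn} whenever $\epsilon\le0$, and $D_\varphi$ is right orthogonal to these objects. Let $B,B'\in D_\varphi$. By Casselman's criterion, all the constituents of their basic stalks are discrete series.

Let $b$ be non-basic. The central exponents of $i_b^*B$ satisfy $\epsilon>0$ for the maximal parabolic subgroups containing one of two opposite parabolic subgroups. Those of $i_b^!B'$ do so for the other one. Hence $R\Hom(i_b^*B,i_b^!B')=0$, and the full faithfulness follows.

There are no extensions in any degree between distinct discrete series, and the self-extensions come from the center \cite{Mey}. So the image is a product of blocks. The object $\pi^+$ represents $B\mapsto R\Hom(\pi,i_b^*B)$, hence it is zero or corresponds to $\pi$.

It follows that $R\Hom(A,\pi^+)$ is finite dimensional for compact $A\in D(G)_\lambda$. For any compact $A$, we pass to the Koszul complex on generators of the ideal of $\lambda$, which kill $\pi^+$. So $\pi^+$ is ULA.
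\end{proof}

The category $\Rep(S_\varphi)$ acts on $D_\varphi$. If $G$ is semisimple, every object of $D_\varphi$ is a sum of shifts of the $\pi^+$.

\subsection{Leading exponent}
The weights of $\lambda$ define a standard parabolic subgroup $P_\lambda$, with Levi subgroup $L$, and a lift $\lambda_L$. They are characterized by the conditions that $\hl$ has weight $0$ and that the roots of destabilizing degree have positive weight. For $\pi$ with parameter $\lambda$, let $\wh(\pi)$ be the Whittaker multiplicity of the part of $r_{\overline P_\lambda}(\pi)$ with parameter $\lambda_L$. This part is also cut out by its central exponent. If all the weights are $0$, then $\wh$ is the usual Whittaker multiplicity.

\begin{lem}\label{lem:wh}
\begin{enumerate}
\item The irreducible $\pi$ with parameter $\lambda$ and $\wh(\pi)\neq0$ correspond bijectively to the irreducible generic representations $\tau$ of $L(F)$ with parameter $\lambda_L$. Such a $\pi$ is a quotient of $i_{P_\lambda}\tau$, and $\wh(\pi)=1$.
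\item For a lift $\lambda_M$ of $\lambda$ to a Levi subgroup of a parabolic subgroup $Q$, there is a Whittaker datum of $M$ such that $\wh(i_Q\tau)=\wh(\tau)$ for all $\tau$ with parameter $\lambda_M$.
\end{enumerate}
\end{lem}
\begin{proof}
Conjugate $M$ so that the weight cocharacter of $\lambda_M$ is that of $\lambda_L$. In the geometric lemma for $r_{\overline P_\lambda}i_Q\tau$, only the trivial double coset contributes to the $\lambda_L$-part. So this part is induced from the corresponding part for $\tau$, which is a representation of $(L\cap M)(F)$. The second claim follows from Rodier's heredity. For $Q=P_\lambda$ the part is $\tau$ itself, and the first claim follows by the second adjunction.
\end{proof}

\section{Atiyah class}\label{sec:At}

In this section, $G$ is semisimple and simply connected. The twist $(1)$ is the cyclotomic character on the leg numbered $0$. We write $\delta=\IC_1$, and $[\Delta_{0i}]$ for the Gysin map of a diagonal in $(\Div^1)^{\{0\}\sqcup I}$.

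\begin{lem}\label{lem:Cas}
There is a morphism $c\colon\delta\to\IC_{\hg^\vee}(1)[2]$ on the local Hecke stack over $\Div^1$ such that
\begin{equation}\label{eq:Cas}
 c\star\mathrm{id}-\mathrm{id}\star c=\sum_{i\in I}[\Delta_{0i}]\cdot\mathrm{coact}_i\colon\ \IC_{1\boxtimes V}\longrightarrow\IC_{\hg^\vee\boxtimes V}(1)[2]
\end{equation}
for all $V\in\Rep(({}^LG)^I)$. Here $\mathrm{coact}_i\colon V\to\hg^\vee\otimes V$ is the action of the $i$-th factor. The space of morphisms $\IC_{1\boxtimes V}\to\IC_{\hg^\vee\boxtimes V'}(1)[2]$ is discrete.
\end{lem}
\begin{proof}
Geometrically, the local Hecke stack has $H^1=0$ and $H^2=H^2(\Gr_G)$. So there is a unique class $\eta$ in $H^2(-,k(1))$ which vanishes on the unit section and has degree $1$ on the Schubert line of each simple factor. By uniqueness, it is additive under convolution. On the fixed point $\xi^\mu$ of a maximal torus $T$, it is $c_1(\kappa(\mu,-))$ plus a class from the base, for a Weyl invariant form $\kappa$. Localization on the Schubert lines shows that $\kappa$ is non-degenerate.

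Let $\eta_V\colon\IC_V\to\IC_V(1)[2]$ be the cup product. We work over a splitting field; the result descends by uniqueness. Over $(\Div^1)^2$, the maps $\eta_V\star\mathrm{id}$ and $\mathrm{id}\star\eta_V$ on $\IC_{V\boxtimes V'}$ agree off the diagonal. By purity for ULA sheaves, their difference is $[\Delta]\cdot\Omega_{V,V'}$ with $\Omega_{V,V'}\in\End_{\hG}(V\otimes V')$. This element is unique, because Satake sheaves have no geometric $\Ext^1$ and $[\Delta]\neq0$ in $H^2((\Div^1)^2,k(1))$.

Using three legs and the additivity of $\eta$, we see that $\Omega$ satisfies the Leibniz rule in $V$ and in $V'$. By Tannaka duality, $\Omega\in(\hg\otimes\hg)^{\hG}$. We restrict to the fixed point given by the highest weights $\mu,\mu'$. The two orders of convolution differ there by the line bundle $\cO(\kappa(\mu,\mu')\Delta)$, up to sign. Hence $\pm\Omega$ is the Casimir element of $\kappa$.

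Now we take the composite
\[
 \delta\to\IC_{\hg}\star\IC_{\hg^\vee}\xrightarrow{\eta\star\mathrm{id}}\IC_{\hg\otimes\hg^\vee}(1)[2]\to\IC_{\hg^\vee}(1)[2],
\]
where the last map is the transpose of $\mathrm{ad}$. We move the leg $0$ past the other legs one at a time. Since the Killing form is non-degenerate, we get \eqref{eq:Cas} after rescaling on each simple factor.

For the last claim, $R\Hom(\delta,\IC_{\hg^\vee})$ lies in degrees $\ge2$ by parity, as $\hg$ has no invariants. The partial diagonals contribute in degrees $\ge2$ by purity.
\end{proof}

The cotangent complex of $\Par_G$ is $\bL=R\Gamma(W,\hg^\vee(1))[1]$ by \cite[VIII.2]{FS}. Thus $c$ gives a natural transformation $c_A\colon A\to\bL*A[1]$. The Gysin map $\hg^\vee[-1]\to\bL$ of a geometric point of $\Div^1$ has cone $\bL_{Z^1}$. We call a morphism $A\to\bL*B[1]$ \emph{negligible} if it factors through $\hg^\vee*B$.

\begin{lem}\label{lem:At}
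Let $A$ be a compact object in the quotient of $D(G)_\lambda$ by a Hecke stable subcategory generated by compact objects. Define $\cF\in\QCoh(\Par_G)$ by $R\Gamma(K\otimes\cF)=R\Hom(A,K*A)$. If $c_A$ is negligible, then the Atiyah class of $\cF|_{Z^1}$ vanishes.
\end{lem}
\begin{proof}
Let $\mathrm{at}_K\colon K\to\bL\otimes K[1]$ be the Atiyah class. We claim that, after fixing the sign of $c$,
\begin{equation}\label{eq:At}
 c_{K*A}-K*c_A=\mathrm{at}_K*A
\end{equation}
naturally in $K$. We use the presentation of $\QCoh(\Par_G)$ as a colimit in \cite[X.1]{FS} (\emph{cf.}\ \cite[\S1]{GKRV}). It shows that a transformation between continuous functors of $K$ is the same as a family of $W^I$-equivariant transformations on the $V\in\Rep(({}^LG)^I)$, functorial in $I$.

The bundle $V$ is pulled back along the evaluation maps from $\Par_G\times BW^I$ to $B({}^LG)$. On the classifying stack, the Atiyah class is $\sum_i\mathrm{coact}_i$. Under Tate duality, the differential of the $i$-th evaluation map is $[\Delta_{0i}]$. So on the $V$ the three terms of \eqref{eq:At} are induced by the three morphisms of kernels in \eqref{eq:Cas}. The identity \eqref{eq:Cas} is coherent in $I$ and $V$, since the mapping spaces are discrete. This proves the claim.

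For $u\colon A\to K*A$, we have $c_{K*A}\circ u=u\circ c_A$. Further, $\mathrm{at}_K\otimes1+1\otimes\mathrm{at}_\cF=\mathrm{at}_{K\otimes\cF}$ kills global sections, naturally in $K$. By \eqref{eq:At} and the self-duality of $\QCoh(\Par_G)$, the class $\mathrm{at}_\cF$ is the commutator with $c_A\in H^1(\bL\otimes\cF)$. It therefore vanishes in $\bL_{Z^1}$.
\end{proof}

The next lemma is a small case of the geometric Casselman--Shalika formula. We follow the method of Ng\^o--Polo \cite{NP}.

\begin{lem}\label{lem:CS}
Let $L$ be a Levi subgroup with maximal unipotent subgroup $U$, and put $\cW=i_{1!}\,\textup{c-Ind}_{U(F)}^{L(F)}\psi$ for a generic character $\psi$. Consider the morphism $T_{\hl}\cW\to\cW(1)[2]$ induced by any morphism $\IC_{\hl}\to\delta(1)[2]$ over $\Div^1$. It is zero on $[\hl,\hl]$. On the center $\mathfrak z$ it is given by a class in $H^2(W,\mathfrak z^\vee(1))$.
\end{lem}
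\begin{proof}
The sheaf $\cW$ is a pushforward from $\Bun_U=[*/U(F)]$, which has no higher cohomology. This gives the second claim.

Regluing at a leg with local equation $\xi$ pulls $\psi$ back to a character sheaf $\cL_\psi$ on the loop group of $U$. For a simple root $\alpha$, its restriction to the line $x_\alpha(u/\xi)$ is the $\psi$-part of the covering $\mathcal{BC}(\cO(1))\to\mathbb A^1$. So it has no compactly supported cohomology there. We put $\Phi(V)=R\Gamma_{\rm c}(S_0,\IC_V\otimes\cL_\psi)$, where $S_0$ is the semi-infinite orbit of the origin.

We stratify $T_V\cW$ by semi-infinite orbits. A stratum on which some simple root line bundle acquires positive degree contributes zero, because $\cL_\psi$ is non-trivial on the automorphisms of the new $U$-bundle on the formal disc. All the strata in the boundary of $S_0$ are of this kind. A morphism to $\delta$ factors through the closure of $S_0$. Hence it suffices to show $\Phi([\hl,\hl])=0$.

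Let $V$ be the quasi-minuscule representation of a simple factor. Its Schubert variety has a resolution by a $\mathbb P^1$-bundle over a flag variety, whose Bruhat cells are indexed by the long roots $\beta$. The pushforward of the constant sheaf is the sum of a shift of $\IC_V$ and a complex $C$ at the origin.

The preimage of $S_0$ is paved by one affine space for each $\beta$. For $\beta<0$ it is a cell over the origin. For $\beta>0$ it is a line bundle over a cell, swept out by the $L^+U$-translates of $x_\beta(u/\xi)$. Without $\cL_\psi$, the sheaf $\IC_V$ contributes the zero weight space of $V$, whose dimension is the number of long simple roots. So $\dim C$ is the number of non-simple long roots. With $\cL_\psi$, exactly the cells with $\beta$ simple drop out. Hence $\Phi(V)=0$.

We compute $\Phi(V\otimes V)$ by stratifying according to the intermediate bundle. Only the weight $0$ and one extreme weight satisfy the sign condition above. The first contributes zero, and the second contributes at most a line. The trivial summand of $V\otimes V$ accounts for that line, so $\Phi$ kills the adjoint summand.
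\end{proof}

\begin{prop}\label{prop:disc}
Let $\pi$ be a discrete series of a quasi-split group with $\wh(\pi)=1$. Then its parameter $\lambda$ is the semisimplification of a discrete parameter, and $\pi^+\neq0$.
\end{prop}
\begin{proof}
Pullback to $\Bun_{G_{\rm sc}}$ commutes with the spectral action for $G_{\rm sc}$ (\cite[Theorem IX.6.1]{FS} and its proof). So we may assume that $G=G_{\rm sc}$.

Let $D^{\rm t}$ be the quotient of $D(G)_\lambda$ by the objects in Lemma \ref{lem:dyn} with $\epsilon<0$. We view it as their right orthogonal. It is Hecke stable by Lemma \ref{lem:fil}, and the basic stalks of its objects have tempered constituents.

The image $\pi^{\rm t}$ of $i_{1!}\pi$ is not zero. Otherwise $B=\cL^j*i_{1!}\pi$ would be supported on non-basic strata for large $j$, by Lemma \ref{lem:dyn}. There every irreducible $\tau$ is the cone of an endomorphism of a finitely generated family of unramified twists. So $R\Hom(B,B)$ would have Euler characteristic $0$. But it is $R\Hom(\pi,\pi)=k$.

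We show that $c_{\pi^{\rm t}}$ is negligible. By Lemma \ref{lem:wh}, there is a surjection of representations $A=\Eis_{P_\lambda}(\cW')\to i_{1!}\pi$, where $\cW'$ is a Bernstein component of some $\cW$. It factors through the $\lambda_L$-part. By \cite{Mey}, the $\pi$-part splits off functorially from the basic stalk of any $B\in D^{\rm t}$. Hence $R\Hom(\pi^{\rm t},B)\to R\Hom(A,B)$ is functorially split injective, and it suffices to treat the composite
\[
 T_{\hg}A\to A(1)[2]\to\pi^{\rm t}(1)[2].
\]
The first map is supported at the trivial modification. So it factors through the quotient in Lemma \ref{lem:fil} formed by the degree $0$ and the destabilizing degrees. On the $\lambda_L$-part, the latter pieces have weights $j>0$. They contribute representations of $W$ of weight $-j-2<-2$, which have no cohomology. The piece of degree $0$ is $\Eis_{P_\lambda}$ of a morphism as in Lemma \ref{lem:CS}. Since $H^2(W,\mathfrak z^\vee(1))$ is the image of the Gysin map, $c_{\pi^{\rm t}}$ is negligible.

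Let $\cF$ be as in Lemma \ref{lem:At} for $\pi^{\rm t}$. Take a point $z\in Z^1$ at which $\cF$ has a non-zero derived fiber, and any arc $\gamma\colon\operatorname{Spec}k'[[t]]\to Z^1$ through $z$. The cohomology modules of $\gamma^*\cF$ are not all zero. By Lemma \ref{lem:At}, they carry an operator $\nabla$ with $[\nabla,t]=1$. So they are not all killed by a fixed power of $t$. Hence a function which is nilpotent on $\pi^{\rm t}$ vanishes on every irreducible component through $z$.

The ideal of $\lambda$ kills $\pi^{\rm t}$, so these components lie in the fiber over $\lambda$. They have dimension $\dim\hG$. The points of the fiber with monodromy conjugate to $N$ form a set of dimension $\dim\hG-\operatorname{rank}Z_{\hG}(\lambda,N)$. Hence these components are closures of orbits of discrete parameters. The section $\sn$ does not vanish on such an orbit. By the same argument, it is not nilpotent on $\pi^{\rm t}$.
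\end{proof}

\section{Traces of Hecke operators}\label{sec:tr}

Let $G$ be semisimple and simply connected. Let $\chi\colon W\to\bQ/\bZ$ be a character of finite order $d$. It cuts out a cyclic extension $E$, with generator $\sigma$ such that $\chi(\sigma)=1/d$. We allow $\chi=0$. We put
\[
 \wt W=\{(w,r)\in W\times\bQ\mid\chi(w)=r\bmod\bZ\},\qquad\zeta=(1,1).
\]

For $V\in\Rep(({}^LG)^I)$, let $H^\chi(V)$ be the categorical trace of $\sigma\circ T_V$ on $D(G_E)$. An element $w\in W$ over $\sigma^j$ gives an isomorphism $\sigma^jT_{V_i}\cong T_{V_i}\sigma^j$ for the $i$-th leg. Combining it with the cyclic symmetry of the trace $j$ times, we get an action of $(w,j/d)$. So $\wt W^I$ acts on $H^\chi(V)$, functorially in $I$, as in \cite{GKRV}.

A datum consisting of $\alpha\colon1\to V$, $\beta\colon V\to1$ and $(\wt w_i)\in\wt W^I$, with $\alpha,\beta$ invariant under the diagonal $\hG$, defines an \emph{excursion operator} $\sS$ on $H^\chi(1)$. It also defines a number $\sS(u)$ for every L-homomorphism $u\colon\wt W\to{}^LG$. For $V\in\Rep(\hG)$, let $t_V$ be the operator given by $V\boxtimes V^\vee$ and $(\zeta,1)$, so that $t_V(u)=\tr(u(\zeta)\mid V)$.

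The stratification of $\Bun_{G_E}$ filters $H^0(H^\chi(1))$. The graded pieces are the twisted cocenters of the $G_b(E)$, and the first step is that of $G(E)$. A ULA sheaf $A$ with a morphism $a\colon\sigma A\to A$ defines a functional $\Theta_{A,a}$ on $H^0(H^\chi(1))$, which extends the twisted character of $i_1^*A$. Moving a Hecke operator around the trace by its adjunction gives
\begin{equation}\label{eq:move}
 \Theta_{A,a}\circ\sS=\Theta_{T_{V'}A,a'} .
\end{equation}
Here $V'$ depends only on $\sS$, and $a'$ is the composite of $a$ with a morphism of vector bundles on $\Par_{G_E}$.

Let $\cE^\chi$ be the space of elliptic tempered virtual characters of $G(E)\rtimes\sigma$, with the elliptic inner product (\cite{Art93}, \cite{MW18}). Every twisted character of finite length agrees on the elliptic set with a unique element of $\cE^\chi$.

\begin{lem}\label{lem:ell}
Assume that $A$ is supported on non-basic strata, or that $(A,a)$ is the extension by zero of a properly induced twisted representation. Then $\Theta_{T_{V'}A,a'}$ vanishes on the elliptic set. For $\chi=0$, this holds for every reductive group and on all the basic strata.
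\end{lem}
\begin{proof}
Fix a test function supported on the elliptic set. Only finitely many strata and Bernstein components contribute. So we may assume that $A=i_{b!}\tau$ or $A=i_{1!}i_Q\tau$, with $\tau$ irreducible. We twist $\tau$ by a one-parameter family of $\sigma$-invariant non-central unramified characters. The value of the character is a regular function of the twist. Up to central twists, only countably many parameters carry a non-zero elliptic character. So the function vanishes outside a countable set, and hence everywhere.
\end{proof}

Let $f\in C_{\rm c}^\infty(G(E))$ be supported on the twisted elliptic set. By \eqref{eq:move}, Lemma \ref{lem:ell} and the density of twisted characters \cite{KR}, \emph{$\sS f$ is the class of a cuspidal function on $G(E)$}. So $\sS$ acts on $\cE^\chi$ by duality, and \eqref{eq:move} computes this action.

\begin{lem}\label{lem:mult}
Let $x$ be a regular parameter of $G_E$. Let $S_x^\sigma$ be the set of its extensions to $\wt W\times\SL_2$, which we assume to be non-empty. It is a bitorsor under $S_x$. Let $(A,a)$ be as above with $A=A^+$ of parameter $x^{\rm ss}$.

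For a vector bundle $K$ on $[\widehat\fa/S_x]$ with a $\sigma$-linear endomorphism, the character of $K*A$ depends only on the trace function $h$ of $K$ on $S_x^\sigma$. We denote it by $h\cdot\Theta_A$. The operator $\sS$ multiplies $h$ by $u\mapsto\sS(u)$.
\end{lem}
\begin{proof}
The bundle $K$ is pulled back from $BS_x$. The morphisms which vanish on $BS_x$ act locally nilpotently, so they do not contribute to traces. This gives the first claim. The construction in \eqref{eq:move} commutes with $K\mapsto K*A$ and with the fiber functor at $(x,u)$. For the fiber functor it gives the number $\sS(u)$.
\end{proof}

For $\chi=0$, by \cite[Theorem 6.5.2]{HKW}, the Hecke operators act on elliptic characters by
\begin{equation}\label{eq:HKW}
 (T_V\Theta)(g)=\sum_{\mu\in X_*(T_g)}\dim V[\mu]\cdot\Theta(g_\mu).
\end{equation}
Here $T_g$ is the centralizer of $g$, and $g_\mu$ is the stable conjugate with invariant $\mu$. For a general reductive group, there is in addition the product of the Kottwitz signs of the two inner forms. Thus $\Theta\in\cE^0$ is stable on the elliptic set if and only if $T_V\Theta=\dim V\cdot\Theta$ for all $V$, as observed in \cite{Fu}. It is then stable everywhere by \cite[Theorem 6.1]{Art96}. Let $\cE^{\rm st}_\lambda$ be the space of stable elements with parameter $\lambda$.

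\begin{lem}\label{lem:scalar}
For $\chi=0$, the operator $\sS$ acts on $\cE^{\rm st}_\lambda$ by $\sS(\lambda)$, where $\lambda$ is extended trivially on $\zeta$.
\end{lem}
\begin{proof}
Put $H=Z_{\hG}(\lambda)$. By \eqref{eq:move}, $\sS$ acts on the $\lambda$-part of $\cE^0$ through $K_0(\Par_\lambda)\otimes k=R(H)\otimes k$, by a class function with value $\sS(\lambda)$ at $1$. The elliptic inner product is the Euler--Poincar\'e pairing \cite{SS}, to which non-basic strata do not contribute. So dual bundles act by adjoint operators, and $R(H)\otimes k$ acts by normal operators. On stable elements it acts through its quotient by the augmentation ideal of $R(\hG)$. This quotient is local Artinian, so the action is by evaluation at $1$.
\end{proof}

\section{Hitchin fibration}\label{sec:Hit}

We keep the notation of \S\ref{sec:tr}. Let $\mathfrak c=G/\!/G$, and let $J\to\mathfrak c$ be the regular centralizer. It is a smooth commutative affine group scheme. It maps canonically to the centralizer of every $g\in G$, and it has a section $\gamma$ which maps to $g$ (\cite[2.1]{Ngo}, \cite[\S2]{Chi}). Let $n$ kill the component groups of its fibers.

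The norm is a bijection between the stable elliptic classes in $G(E)\rtimes\sigma$ and in $G(F)$, since $H^1(E,G)=1$ and $H^2(F,T)=0$ for anisotropic $T$. On both sides, the classes in a stable class form a torsor under $H^1(F,T)$. The norm preserves the elliptic measures, because its Jacobian $|d|^{\dim T}$ is the ratio of the Weyl discriminants.

By \cite[XI]{MW16}, for a stable $\Theta\in\cE^0$, the composite of $\Theta$ with the norm is an element $\bc(\Theta)$ of $\cE^\chi$. Thus $\bc$ is an isometry onto the elements of $\cE^\chi$ which are stable on the elliptic set.

\begin{thm}\label{thm:bc}
Assume that $\chi=n^2\chi_0$ for a character $\chi_0$, and that $\ell$ is large.
\begin{enumerate}
\item The operator $t_V$ acts on $\cE^\chi$ by the formula \eqref{eq:HKW}, up to replacing $V$ by its dual. Hence the image of $\bc$ is the joint eigenspace $t_V=\dim V$, and it is orthogonal to the other joint eigenspaces.
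\item Every excursion operator $\sS$ acts on $\bc(\cE^{\rm st}_\lambda)$ by $\sS(\lambda)$.
\end{enumerate}
\end{thm}

Taking the $\wt w_i$ in $W_E$ gives Theorem \ref{thmi:bc}. The rest of this section proves Theorem \ref{thm:bc}.

Let $e$ be the order of $\chi_0$, and put $\chi_1=n\chi_0$. We take $\ell$ prime to $e$, to the orders of the $H^1(F,T)$, and to the pro-orders of the compact subgroups of $G(E)$. The traces and the excursion operators are defined integrally and commute with change of coefficients. So it suffices to prove the required identities between elliptic orbital integrals modulo every power of $\ell$. We use a finite coefficient ring $\Lambda$ accordingly.

\subsection{Function field of the curve}
We call an algebraically closed perfectoid field $C$ of characteristic $p$ \emph{large} if it is spherically complete, with value group $\mathbb R_{>0}$ and uncountable residue field. The following is a case of a conjecture of Fargues \cite{Far}.

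\begin{lem}\label{lem:cd}
For large $C$, the function field $K$ of the algebraic curve $X_C$ has cohomological dimension at most $1$.
\end{lem}
\begin{proof}
Otherwise a finite extension of $K$ carries a non-trivial central division algebra. Its norm is an anisotropic form over $K$, of degree $s$ in $v>s$ variables. It stays anisotropic after an unramified extension of $F$ of large prime degree. So we may assume that $F$ contains $\mu_l$ for a prime $l>s$ with $l\neq p$.

We may take the coefficients in $H^0(\cO(j_0))$. They are defined over a subfield $C_1\subset C$ with a countable dense subset. Every complete extension of $C_1$ with a countable dense subset embeds into $C$ over $C_1$. So the form has no zero over any extension of $C_1$. For every $j>0$, it gives a morphism of diamonds
\[
 Y=\mathcal{BC}(\cO(j))^v\setminus0\longrightarrow Y'=\mathcal{BC}(\cO(sj+j_0))\setminus0 ,
\]
which is equivariant for free actions of $\mu_l$.

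By \cite[II.3.5, V.2.1]{FS} and Poincar\'e duality, $Y$ and $Y'$ have the $\mathbb F_l$-cohomology of spheres of dimensions $2vj-1$ and $2(sj+j_0)-1$. Hence $H^i(\mu_l,\mathbb F_l)$ injects into $H^i(Y/\mu_l)$ for $i<2vj-1$. On the other hand, $Y'/\mu_l$ has finite cohomological dimension, so the Gysin sequence gives $H^i(Y'/\mu_l)=0$ for $i\ge2(sj+j_0)$. This is a contradiction for large $j$.
\end{proof}

\subsection{Hitchin spaces}
We base change to an algebraically closed perfectoid field of characteristic $p$. Let $\mathbb D$ be the base change of $\operatorname{Spd}\mathbb C_p$. It is a connected $W$-torsor over $\Div^1$, and a point of it lifts a leg to $X_{E'}$ for every finite $E'/F$.

Fix $V\in\Rep(({}^LG)^I)$. Let $\cM^\chi\to\mathbb D^I$ classify a $G$-bundle $\mathscr E$ on $X_{S,E}$ together with a modification $\phi\colon\sigma^*\mathscr E\dashrightarrow\mathscr E$ at the legs, bounded by $V$. By the K\"unneth formula and the Bernstein--Zelevinsky duality of \cite[V]{FS}, the trace of a functor given by a kernel is the compactly supported cohomology of the kernel along the diagonal. Hence \emph{the $!$-pushforward of $\IC_V$ from $\cM^\chi$ to $\mathbb D^I$ is the constant complex $H^\chi(V)$}.

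Where the legs are disjoint, the cyclic symmetry for the $i$-th leg replaces $\mathscr E$ by its modification along $\phi$ at that leg only. This describes the action of $\wt W^I$ geometrically. For $V=1$, the part of $\cM^\chi$ with $\mathscr E$ trivial is the quotient of $G(E)$ by twisted conjugation.

The characteristic polynomial of $\phi^d$ gives the Hitchin map $\cM^\chi\to B$. Here $B$ is a space of sections of $\mathfrak c$ on $X_S$ with bounded poles at the legs, and it does not depend on $\chi$. Let $\cK^\chi$ be the $!$-pushforward of $\IC_V$ to $B$. It is overconvergent.

\subsection{Hecke correspondences}
Let $y\in\mathbb D$ be disjoint from the legs. On the formal disc at $y$, the pair $(\mathscr E,\phi^d)$ is a point of the adjoint quotient $\mathscr S_G=[L^+G/L^+G]$. Let $p_1,p_2\colon\mathrm{Fix}_G\to\mathscr S_G$ be the groupoid of the modifications which are preserved by the automorphism. The elements of $H^0(\mathrm{Fix}_G,p_1^!\Lambda)$ with bounded support form an algebra under convolution. Pulling them back to $\cM^\chi$, we get cohomological correspondences over $B$, which act on $\cK^\chi$.

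The operator $t_{V'}$ is of this form. Indeed, creation, the cyclic symmetry and annihilation for $V'\boxtimes V'^\vee$ take place on the disc at $y$. Creation and annihilation are the coevaluation and evaluation for the Verdier duality of $\IC_{V'}$ (\cite[VI.8]{FS}). So the composite is the relative characteristic class of $\IC_{V'}$ in the sense of \cite{LZ}.

Over the locus where the reduction of the automorphism is regular semisimple, $\mathrm{Fix}_G$ consists of the points $\xi^\mu$. The value of the class at $\xi^\mu$ is $\dim V'[\mu]$ by \cite[Theorem 5.1.3]{HKW}. Restricting to the fibers over elliptic points of $\mathfrak c(F)$, we obtain the first claim of Theorem \ref{thm:bc}.

Let $\fm\subset R(\hG)\otimes\Lambda$ be the augmentation ideal. Let $a$ be a geometric point of $B$. At all but finitely many $y$, it lifts on the formal disc to a point $s$ of a maximal torus such that each $\alpha(s)-1$ is zero or a unit. We call such a $y$ \emph{general} for $a$.

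\begin{lem}\label{lem:Hecke}
The operators $t_{V'}$ on $H^*(\cK^0_a)$ are independent of $y$, and define an action of $R(\hG)$. Let $y$ be general and let $\mu$ be a cocharacter of $J_a$ at $y$. Then the modification by $\mu$ satisfies a monic polynomial over $R(\hG)$ which is a power of $X-1$ modulo $\fm$.
\end{lem}
\begin{proof}
The point $y$ moves in a connected diamond, which gives the independence.

Let $L$ be a Levi subgroup over the disc. Let $\mathscr S_L^\circ\subset\mathscr S_L$ be the locus where $1-g$ is invertible on $\operatorname{Lie}G/\operatorname{Lie}L$. For such a $g$, all the fixed points in $\Gr_G$ lie in $\Gr_L$. So the convolution algebra of $\mathscr S_G$ maps to that of $\mathscr S_L^\circ$.

We show that the latter injects into the algebra of the regular semisimple locus. After passing to finite jets, a Schubert stratum of $\mathrm{Fix}_L$ is the adjoint quotient of the connected smooth group $L^+L\cap\xi^\nu L^+L\,\xi^{-\nu}$. It is smooth of the same dimension as $\mathscr S_L$. So its relative dualizing complex is a local system in degree $0$. The part over $\mathscr S_L^\circ$ is connected and meets the regular semisimple locus. The injectivity follows by induction on the strata.

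On the regular semisimple locus, $t_{V'}$ is the character of $V'$ in $\Lambda[X_*(T)]$. For $L=G$, this gives the action of $R(\hG)$.

For general $y$, let $L$ be the smallest Levi subgroup containing the centralizer of $s$. On the disc at $y$, every point of $\cM^0_a$ has a canonical reduction to $\mathscr S_L^\circ$, and $Z(L)^0$ is the maximal torus of $J_a$. The modification by $\mu$ belongs to the algebra of $\mathscr S_L^\circ$. By the injectivity, it satisfies $\prod_w(X-e^{w\mu})$, where $w$ runs over the Weyl group.
\end{proof}

Choose generators $[V_j]-\dim V_j$ of $\fm$ for $1\le j\le r$, and distinct classical points $y_j$. Let $\Omega\subset\mathbb D^I$ be the open subset defined by two conditions:
\begin{itemize}
\item the legs avoid the $y_j$ in $X$;
\item legs which agree in $X$ agree in the covering cut out by $\chi_0$.
\end{itemize}
Let $\Omega^\circ\subset\Omega$ be the locus of disjoint legs, which is stable under $W^I$. Both are complements of divisors, hence connected (\emph{cf.}\ \cite[VI.9]{FS}). From now on we work over $\Omega$.

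Let $\cK^{\chi,\flat}$ be the Koszul complex of $\cK^\chi$ for the operators $t_{V_j}-\dim V_j$ at $y_j$. These operators commute coherently. Indeed, each is a zigzag of proper pullbacks and morphisms of sheaves which is local at $y_j$, and we can take the external product of the zigzags. We have a map $\cK^\chi\to\cK^{\chi,\flat}$. It is compatible with $\wt W^I$ over $\Omega^\circ$, and with creation and annihilation over the diagonal.

\subsection{Twist by a gerbe}
Let $\cG_\chi=[X_E/\bZ]$, which is a $\bZ$-gerbe on $X$. Away from the legs, a point of $\cM^\chi$ is a $G$-bundle on $\cG_\chi$. Locally on $X$, it is a bundle with the automorphism $g=\phi^d$, and the gluing is twisted by powers of $g$. Hence, over $a\in B(S)$, the space $\cM^\chi_a$ is the twist of $\cM^0_a$ by the $J_a$-gerbe
\[
 \gamma_*\cG_\chi=[n]_*\gamma_*\cG_{\chi_1}.
\]

Let $Z\subset X_S$ be the union of the legs and the $y_j$, and let $\jmath$ be the inclusion of its complement. By the definition of $\Omega$, the covering cut out by $\chi_0$ has a given section near $Z$. This trivializes our gerbes near $Z$.

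We put $\cP(S)=H^1_{\text{\'et}}(X_S,\jmath_!J_a)$. Let $\cQ(S)$ be the set of trivializations of $\gamma_*\cG_{\chi_1}$ on $X_S\setminus Z$ which extend the given one near $Z$. These objects have no automorphisms, since $H^0(X_S,\jmath_!J_a)=0$.

The group $\cP(S)$ acts on $\cM^0_a$ by twisting through $[n]\colon J\to J$. Every $q\in\cQ(S)$ gives an isomorphism $\cM^\chi_a\cong\cM^0_a$. Nothing is changed near $Z$. So $\cP(S)$ acts on $\cK^{0,\flat}|_S$, and $q$ gives $\cK^{\chi,\flat}|_S\cong\cK^{0,\flat}|_S$.

\begin{lem}\label{lem:Q}
The set $\cQ(S)$ is non-empty v-locally on $S$.
\end{lem}
\begin{proof}
We may assume that $S$ is a product of points with large fields. Then all its connected components have large fields. Up to sign, the obstruction is the image of a class $o\in H^2(X_S,\jmath_!J^0_a[e])$. This class is the cup product of $\chi_0$ with the torsor of $e$-th roots of $\gamma^n\in J^0_a$.

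On a connected component, $o$ comes from the algebraic curve. It vanishes at the generic point by Lemma \ref{lem:cd}, so it is a sum of classes supported at closed points $z$. Let $T$ be the maximal torus of the generic fiber of $J_a^0$. The local group at $z$ is a quotient of $T(K_z)/e$. The group $T(K)$ surjects onto any finite product of these, as we see by taking norms from a splitting field. Hence we can move the support to general points. Then $o=\sum\mu_i[z_i]$, with cocharacters $\mu_i$ of $J_a$ at $z_i$.

The divisors $z_i$ and the cocharacters $\mu_i$ extend to a neighborhood of the component. So does the equality, since \'etale cohomology commutes with limits of spatial diamonds. Each class $\mu_i[z_i]$ vanishes in $H^2(X_S,\jmath_!J_a)$ by the Kummer sequence.
\end{proof}

\begin{lem}\label{lem:unip}
For $u\in\cP(S)$, we have $\cK^{0,\flat}|_S[(u-1)^{-1}]=0$.
\end{lem}
\begin{proof}
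We check this at a geometric point $a$ with a large field. We extend $J_a$ to a smooth affine group scheme on the algebraic curve. By GAGA, the torsor $u$ is algebraic. Its image under $[n]\colon J_a\to J_a^0$ is generically trivial by Lemma \ref{lem:cd}. So $u$ acts on $\cM^0_a$ as regluing by an id\`ele of $J^0_a$.

The generic fiber of $J^0_a$ is the product of a torus $T$ and a vector group. Let $K'$ split $T$. Locally the norm from $K'$ is surjective. So, modulo $J_a^0(K)$, our id\`ele is a product of elements of three kinds: unipotent elements, norms of units, and modifications by cocharacters at general points.

Those of the first two kinds lie in connected groups acting on $(\cM^0_a,\IC_V)$, so they act trivially on $H^*(\cK^0_a)$. Those of the third kind commute with $R(\hG)$. By Lemma \ref{lem:Hecke}, they act unipotently on the Koszul homology of $H^*(\cK^0_a)$, which is killed by $\fm$. The spectral sequence of the Koszul complex gives the claim.
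\end{proof}

An action of an abelian group $\cP$ with the property in Lemma \ref{lem:unip} extends uniquely to an action of $\cP[1/e]$ with the same property. Indeed, we may assume that $\cP$ is finitely generated. Then multiplication by $e$ is an automorphism of the completion of $\Lambda[\cP]$ at the augmentation ideal.

The gerbe $[e]_*\cG_{\chi_1}$ has a canonical trivialization, compatible with the given sections. This defines $\nu\colon\cQ\to\cP$ with $\nu(uq)=u^e\nu(q)$. Thus $\nu(q)^{-1/e}\circ q$ is coherently independent of $q$, and functorial in $S$. By Lemma \ref{lem:Q} and v-descent, we obtain an isomorphism
\[
 \Psi\colon\cK^{\chi,\flat}\xrightarrow{\ \sim\ }\cK^{0,\flat}
\]
on $B$. Over the diagonal it commutes with creation and annihilation, since these are local at the legs.

\begin{lem}\label{lem:equiv}
Let $(w,r)\in\wt W$ act on one leg. Write $r=nr_1+j$, where $r_1$ lifts $\chi_1(w)$ and $j\in\bZ$. Over $\Omega^\circ$, the operator $\zeta^n$ is locally unipotent on $\cK^{0,\flat}$, and
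\[
 \Psi\circ(w,r)=(\zeta^n)^{r_1}\zeta^j\,w\circ\Psi .
\]
\end{lem}
\begin{proof}
On both spaces, $\zeta$ is regluing by $\gamma$ at the leg. It commutes with $\cP$ and with every $q$, hence with $\Psi$. Let $u_0\in\cP$ be the trivial torsor with its trivialization near the leg changed by $\gamma$. Then $u_0$ acts as $\zeta^n$, which is therefore locally unipotent.

The element $w$ changes the section near the leg by $\chi_1(w)$. The lift $r_1$ identifies the two resulting trivializations of $\cG_{\chi_1}$. This identification induces the action of $(w,nr_1)$ on $\cM^\chi$. It transports $q$ to an element $q'$ with $q'\circ(w,nr_1)=w\circ q$.

The identification moves the canonical trivialization of $[e]_*\cG_{\chi_1}$ near the leg by the integer $er_1$. So $\nu(q')$ differs from the transport of $\nu(q)$ by $u_0^{-er_1}$, where the sign is fixed by the case $w=1$. The formula follows.
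\end{proof}

\subsection{End of the proof}
Let $f'$ and $f$ be functions on the elliptic sets of $G(E)\rtimes\sigma$ and $G(F)$ with the same stable orbital integrals. Let $\sS$ be given by $(V,\alpha,\beta,\wt w)$, and let $w\in W^I$ be the image of $\wt w$.

We first take $V=1$. The fiber over an elliptic $a\in\mathfrak c(F)$ is a torsor under $\Bun_T=\coprod_{H^1(F,T)}[*/T(F)]$. So $\cK^\chi_a$ lies in degree $0$ and records the orbital integrals. By \eqref{eq:HKW}, the quotient $H^0(\cK_a^{\chi,\flat})$ is $\Lambda$, through the stable orbital integral. This quotient is respected by $\cP$ and by $q$. Hence $\Psi$ preserves elliptic stable orbital integrals, and sends the class of $f'$ to that of $f$.

Let $\mathscr H$ be the $0$-th cohomology sheaf of the $!$-pushforward of $\cK^{0,\flat}$ to $\Omega$. That pushforward is a finite iterated cone of constant complexes. So $\mathscr H$ has a finite filtration by constant sheaves, and a section which vanishes at one point vanishes everywhere.

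The sections $\Psi(\alpha f')$ and $\alpha f$ of $\mathscr H$ agree on the diagonal, hence on $\Omega$. By Lemma \ref{lem:equiv}, we have
\[
 \Psi(\wt w\,\alpha f')=p((\zeta_i)_{i\in I})\,w\,\alpha f
\]
on $\Omega^\circ$. Here $p$ is a Laurent polynomial with $p(1,\dots,1)=1$, obtained by truncating binomial series. Both sides are defined on $\Omega$, so they agree on the diagonal. We apply $\beta$ there. It follows that $\sS f'$ and $\beta\,p(\zeta)\,w\,\alpha f$ have the same elliptic stable orbital integrals in $\Lambda$.

By Lemma \ref{lem:scalar}, we may drop $p(\zeta)$ without changing these integrals. The resulting identity does not depend on $\Lambda$, so it holds in $k$. Both $\sS f'$ and $\beta w\alpha f$ are cuspidal. For $\Theta\in\cE^{\rm st}_\lambda$, we conclude
\[
 \bc(\Theta)(\sS f')=\Theta(\beta w\alpha f)=\sS(\lambda)\,\Theta(f)=\sS(\lambda)\,\bc(\Theta)(f').
\]
This proves Theorem \ref{thm:bc}.\qed

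\section{Inductive formula}\label{sec:ind}

We say that a discrete parameter $\varphi$ of a quasi-split group is \emph{good} if the following two conditions hold for every Whittaker datum.
\begin{itemize}
\item There is exactly one discrete series $\pi_1$ of $G(F)$ with parameter $\varphi^{\rm ss}$ and $\wh(\pi_1)=1$.
\item For $\rho\in\Irr(S_\varphi)$, the sheaf $\rho*\pi_1^+$ is a shift of $\pi_\rho^+$ for a discrete series $\pi_\rho$, and the $\pi_\rho^+$ are pairwise distinct.
\end{itemize}
We show that every discrete parameter is good.

\subsection{Reductions}

\begin{lem}\label{lem:isog}
Let $\varphi'$ be the parameter of $G_{\rm sc}$ induced by $\varphi$. If $\varphi'$ is good, then so is $\varphi$.
\end{lem}
\begin{proof}
Let $\mathrm{res}$ be the pullback to $G_{\rm sc}$. Take a discrete series $\pi_1$ whose restriction contains the representation $\pi_1'$ attached to $\varphi'$. After a twist by a character, it has parameter $\varphi^{\rm ss}$. We have $\wh(\pi_1)=1$, so $\mathrm{res}\,\pi_1$ is multiplicity free. Its length is therefore the number of characters of $G(F)/G_{\rm sc}(F)$ fixing $\pi_1$.

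Let $\overline S$ be the image of $S_\varphi$ in $S_{\varphi'}$. The group $\Xi=S_{\varphi'}/\overline S$ is the stabilizer of $\varphi$ in $H^1(W,Z(\hG))$. So the length is at most $|\Xi|$. On the other hand, the characters of $\Xi$ fix $\mathrm{res}\,\pi_1^+$, and they move $\pi_1'$ freely. Hence $\mathrm{res}\,\pi_1^+=k[\Xi]*\pi_1'^+$, and all of $\Xi$ fixes $\pi_1$. Two choices of $\pi_1$ differ by a twist in $\Xi$, so $\pi_1$ is unique.

For $\rho'\in\Rep(S_{\varphi'})$, let $c$ be the total multiplicity of $\pi_1$ in the cohomology of $\rho'*\pi_1^+$. Applying $\mathrm{res}$, we get
\[
 c\,|\Xi|\le\dim\Hom_{S_{\varphi'}}(k[\Xi],\rho'\otimes k[\Xi])=|\Xi|\dim\rho'^{\overline S}.
\]
So $\pi_1$ does not occur in $\rho*\pi_1^+$ for a non-trivial $\rho\in\Irr(\overline S)$. The other $\rho\in\Irr(S_\varphi)$ change the connected component of $\Bun_G$.

By adjunction, the $\rho*\pi_1^+$ are mutually orthogonal, and have the same self-extensions as $\pi_1^+$. By Proposition \ref{prop:L2}, each is a complex of finite length in the block of a discrete series. It has only scalar endomorphisms and no negative self-extensions, so it is a shift of the simple object.
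\end{proof}

\begin{lem}\label{lem:even}
Let $\Pi$ be a set of discrete series in $D_\varphi$, finite on each basic stratum, such that the sums of shifts of the $\pi^+$ for $\pi\in\Pi$ are stable under $\Rep(S_\varphi)$. Then only even shifts occur in $\rho*\pi^+$. The formal degree satisfies $d(T_V\pi^+)=\dim V\cdot d(\pi)$.
\end{lem}
\begin{proof}
On the elliptic set near $1$, the constant term in the expansion of $\Theta_\pi$ is $d(\pi)$ times the Steinberg character. By \eqref{eq:HKW} and Lemma \ref{lem:ell}, the second claim holds if $d$ is extended with alternating signs.

The multiplicities counted without signs form a representation of $R(S_\varphi)$ in which duals act by transposes. So $T_V$ has norm at most $\dim V$ there. For the positive vector $d$, it satisfies $T_Vd\ge\dim V\cdot d$ entrywise. Comparing norms for $V$ and $V^\vee$ forces equality, so no odd shift occurs. Every $\rho$ is contained in some $V$.
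\end{proof}

In the rest of this section, $G$ is semisimple and simply connected. Let $\Pi_0$ be the set of discrete series with parameter $\lambda=\varphi^{\rm ss}$ and $\wh=1$. They lie in $D_\varphi$ by Proposition \ref{prop:disc}. We put
\[
 m(\varphi)=\sum_{\pi,\pi'\in\Pi_0}\dim\Ext^*(\pi'^+,k[S_\varphi]*\pi^+)\in\bZ_{\ge0}\cup\{\infty\}.
\]
The diagonal terms are positive. By adjunction, $\varphi$ is good if and only if $m(\varphi)=1$ for every Whittaker datum.

\begin{lem}\label{lem:norm}
The square of the norm of the functional $\wh$ on $\cE^{\rm st}_\lambda$ is $m(\varphi)/|S_\varphi|$. In particular, $m(\varphi)$ is independent of $\ell$.
\end{lem}
\begin{proof}
Consider a tempered representation with $\wh=1$ which is contained in an induction from a discrete series of a proper Levi subgroup. By Lemma \ref{lem:wh} and Proposition \ref{prop:disc}, its parameter has a pure lift which is not discrete. So its parameter is not $\lambda$. Hence $\wh(\Theta)=\sum_{\pi\in\Pi_0}\langle\Theta,\Theta_\pi\rangle$ on $\cE^{\rm st}_\lambda$.

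The characters of the discrete series in $D_\varphi$ are orthonormal. On their span, the projection to the stable part is $k[S_\varphi]/|S_\varphi|$. We conclude by Lemma \ref{lem:even}.
\end{proof}

\subsection{Base change of the Whittaker functional}
We use the Whittaker datum $\psi\circ\tr_{E/F}$ over $E$. For a representation of $G(E)\rtimes\sigma$, let $\wh^\sigma$ be the trace of $\sigma$ on the space whose dimension is $\wh$. The argument for the next lemma is modeled on those of Konno and Varma \cite{Kon}, \cite{Var17}.

\begin{lem}\label{lem:whbc}
In the situation of Theorem \ref{thm:bc}, we have $\wh^\sigma(\bc\Theta)=\wh(\Theta)$ for $\Theta\in\cE^{\rm st}_\lambda$.
\end{lem}
\begin{proof}
By Casselman's formula and its twisted version \cite{Rog}, the character identity passes to the Jacquet modules for $\overline P_\lambda$, and to their parts with a given central exponent. So let $\Theta$ and $\Theta'$ be virtual characters of $L(F)$ and $L(E)\rtimes\sigma$ related by the norm. We have to compare their Whittaker multiplicities.

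Put $\mathfrak l=\operatorname{Lie}L$. Near $0$, there is an analytic map $\eta\colon\mathfrak l(E)\to\mathfrak l(F)$ such that $\exp X$ is twisted conjugate to $\exp(\eta(X)/d)$. We have $\eta(X)=\tr X+O(X^2)$ and $\Theta'(\exp X)=\Theta(\exp\eta(X))$. Let $Y$ be the regular nilpotent element attached to $\psi$, and let $\varpi$ be a uniformizer of $F$.

By \cite{MW87} and \cite{Var14}, for large $j$ the Whittaker space is isomorphic to the eigenspace of $\exp(\varpi^j\mathfrak l_0)$ for the character $\psi(\langle\varpi^{-2j}Y,\tr X\rangle)$. Here $\mathfrak l_0$ is a suitable $\sigma$-stable lattice. The isomorphism is the projection composed with an element of the torus over $F$, so it commutes with $\sigma$. Thus the trace of $\sigma$ is the value of $\Theta\circ\exp$ on the pushforward $h_j$ under $\eta$ of the corresponding idempotent.

By non-stationary phase, for large $j$ the Fourier transform of $h_j$ is supported in $\varpi^{-2j}$ times an arbitrarily small neighborhood of $Y$. This set meets no nilpotent orbit except that of $Y$. By the local character expansion, the trace is a constant times the coefficient of this orbit in $\Theta$, where the constant is independent of $\Theta$. That coefficient is the Whittaker multiplicity of $\Theta$. The example $i_B(1)$ shows that the constant is $1$.
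\end{proof}

\subsection{Descent}
Let $E/F$ and $\ell$ be as in Theorem \ref{thm:bc}. Let $\varphi$ be discrete, and let $x$ be its restriction to $W_E\times\SL_2$. The group $S_\varphi$ is finite, and is the fixed group of an automorphism of finite order of the reductive group $S_x$. Hence $S_x^0$ is a torus, and $x$ is regular.

The centralizer of $S_x^0$ gives a Levi subgroup $M$ of $G_E$, and a bounded discrete parameter $x_M$ of $M$. We call $u\in S_x^\sigma$ \emph{elliptic} if $\det(1-u\mid\fa)\ne0$. Then its $S_x$-conjugacy class is open and closed. Let $\varepsilon_u$ be the characteristic function of this class.

Suppose that $\wh^\sigma$, on the part of $\cE^\chi$ with parameter $x^{\rm ss}$, is the inner product with a vector
\[
 v=\sum_uv_u,\qquad\sS v_u=\sS(u)v_u,
\]
where $u$ runs over the elliptic classes. We apply Theorem \ref{thm:bc}. If $u(\zeta)\neq1$, then $v_u$ is orthogonal to the image of $\bc$. If $u(\zeta)=1$, then $u$ is a discrete parameter of $G$, and $v_u$ lies in $\bc(\cE^{\rm st}_{u^{\rm ss}})$. Only the class of $\varphi$ has semisimplification $\lambda$. By Lemmas \ref{lem:norm} and \ref{lem:whbc}, we obtain
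\begin{equation}\label{eq:ind}
 m(\varphi)=|S_\varphi|\cdot\langle v_\varphi,v\rangle .
\end{equation}

\begin{prop}\label{prop:step}
If $x_M$ is good, then $m(\varphi)=1$.
\end{prop}
\begin{proof}
Let $\tau$ be the discrete series of $M(E)$ attached to the trivial representation of $S_{x_M}$. We put $I=i_Q\tau$, for a parabolic subgroup $Q$ with Levi subgroup $M$. By Lemma \ref{lem:wh} and Proposition \ref{prop:disc}, there is exactly one tempered $\pi$ with parameter $x^{\rm ss}$ and $\wh(\pi)=1$. It occurs once in $I$. We normalize the action of $\sigma$ on it by $\wh^\sigma(\pi)=1$.

We put $R=S_x/S_{x_M}$ and $R^\sigma=S_x^\sigma/S_{x_M}$. By the uniqueness of $\tau$, these are the stabilizers of $\tau$ in the Weyl group of $M$ and in its twisted coset. Distinct elements of either act differently on $\fa$.

By Lemma \ref{lem:dyn}, we have $I^+=\Eis_Q(\tau^+)$. This sheaf is ULA with basic stalk $I$. Morphisms between the bundles $V$ on $\Par_{G_E}$ are generated by excursion maps. So Lemma \ref{lem:fil} gives
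\begin{equation}\label{eq:rho}
 \rho*\Eis_Q(\tau^+)\cong\Eis_Q(\rho|_{S_{x_M}}*\tau^+)\qquad(\rho\in\Rep(\pi_0S_x)),
\end{equation}
compatibly with tensor products; there is only one graded piece because $S_x^0$ acts trivially on $\rho$. In particular, $I^+$ is a module over the algebra of functions $\cO(R)\in\Rep(R)$. Morphisms between two such modules are graded by $R$, and $\sigma$-linear morphisms are graded by $R^\sigma$.

We show that the normalized intertwining operator $J_r$, for $r$ in $R$ or $R^\sigma$, has degree $r$. Take a generic $t\in\fa$, and let $I_t$ be the induction of the unramified twist of $\tau$ by $\varepsilon t$ over $k[\varepsilon]/\varepsilon^2$. The tautological section of $\fa$ on $[\widehat\fa/S_x]$ acts on the $\cO(R)$-module $I_t^+$ as $\varepsilon t$. The operator $J_r$ extends to $I_t\to I_{rt}$. Its component of degree $r'$ is killed by $\varepsilon(r't-rt)$. So for $r'\neq r$ this component vanishes modulo $\varepsilon$.

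The $J_r$ for $r\in R$ span $\End(I)$ by Harish-Chandra's theorem, and we have shown that they are linearly independent. So $R$ is the analytic R-group, and $I^+$ is a simple $\cO(R)$-module which is isomorphic to all its twists. The module $\cO(R)*\pi^+$ is a summand of $\cO(R)*I^+\cong(I^+)^{|R|}$, and $\Hom(\pi,I)=k$. Hence $\cO(R)*\pi^+\cong I^+$.

For $r\in R^\sigma$, we normalize $J_r$ to agree with $\sigma$ on $\pi$, and let $\Theta_r$ be its twisted character. Under the above isomorphism, $J_r$ is the $\sigma$-linear map given by translation by $r$ on $\cO(R)$. Indeed, both have degree $r$ and they agree on $\pi$. In the notation of Lemma \ref{lem:mult}, this says
\[
 \Theta_r=|Z_R(r)|\sum_{u\mapsto r}\varepsilon_u\cdot\Theta_\pi
\]
for elliptic $r$, where the sum is over the classes above the class of $r$.

These $\Theta_r$ are the only members of the standard orthogonal basis of $\cE^\chi$ which involve $\pi$. We have $\wh^\sigma(\Theta_r)=1$. By the orthogonality relations \cite[7.3]{MW18}, we have $\langle\Theta_r,\Theta_r\rangle=|Z_R(r)|\,|\det(1-r\mid\fa)|$. Therefore $\wh^\sigma$ is represented by $v=\sum_uv_u$ with
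\[
 v_u=|\det(1-u\mid\fa)|^{-1}\,\varepsilon_u\cdot\Theta_\pi .
\]
By Lemma \ref{lem:mult}, these are eigenvectors as required for \eqref{eq:ind}.

Let $z$ be the order of the centralizer of $\varphi$ in $\pi_0S_x$. Then $z\varepsilon_\varphi$ is the trace function of the translation by $\varphi$ on $\cO(\pi_0S_x)=\cO(R)\oplus K$, where $K$ has no $S_{x_M}$-invariants. By \eqref{eq:rho} and the goodness of $x_M$, the sheaf $K*\pi^+$ involves only inductions of discrete series which are not conjugate to $\tau$. So its character is orthogonal to $v$. The summand $\cO(R)$ contributes $\wh^\sigma(\Theta_r)=1$. Thus
\[
 \langle v_\varphi,v\rangle=\frac1{z\,|\det(1-\varphi\mid\fa)|}=\frac1{|S_\varphi|},
\]
and the claim follows from \eqref{eq:ind}.
\end{proof}

\begin{prop}\label{prop:base}
If $G$ is split and $\varphi$ is trivial on $W$, then $m(\varphi)=1$.
\end{prop}
\begin{proof}
For $u\in S_\varphi$, let $\varphi_u$ be the unramified twist of $\varphi$ which sends Frobenius to $u$. It is discrete. We first show that $m(\varphi_u)\ge1$.

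Kazhdan--Lusztig \cite[Theorem 8.3]{KL} attach an Iwahori spherical discrete series of $G_{\rm ad}(F)$ to a lift of $\varphi_u$ and the trivial enhancement. Its exponents are given by the Borel subgroups containing the Weil--Deligne parameter. These include the ones in the Jacobson--Morozov parabolic subgroup. So the part of the Jacquet module which defines $\wh$ is not zero. Up to a central twist, it is a unitary unramified principal series of a group with connected center. This is irreducible and generic. Restricting to $G(F)$, we get a discrete series with $\wh=1$.

Let $E/F$ be unramified, of degree the exponent of $S_\varphi$. Then $x$ is discrete, $S_x=S_\varphi$, and $S_x^\sigma=\{\varphi_u\}$. By the above, there is a discrete series $\pi$ of $G(E)$ with parameter $x^{\rm ss}$ and $\wh(\pi)=1$.

We show that $\pi$ is the only irreducible representation with these two properties. The parameter $\lambda_L$ for $x^{\rm ss}$ is central. Consider a generic representation of $L(E)$ with this parameter. Its cuspidal support is generic, so it has a discrete parameter by Proposition \ref{prop:disc}. Hence the support is a character of the torus, and the representation is the unique generic constituent of the principal series. Lemma \ref{lem:wh} gives the uniqueness.

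Thus \eqref{eq:ind} applies to every $\varphi_u$, with $v=\Theta_\pi$ and $v_u=\varepsilon_u\cdot\Theta_\pi$. Summing over the conjugacy classes of $S_\varphi$, we get
\[
 \sum_u\frac{m(\varphi_u)}{|Z_{S_\varphi}(u)|}=\langle v,v\rangle=1=\sum_u\frac1{|Z_{S_\varphi}(u)|}.
\]
Hence $m(\varphi_u)=1$ for all $u$.
\end{proof}

\begin{thm}\label{thm:good}
Every discrete parameter of a quasi-split group is good.
\end{thm}
\begin{proof}
We use induction on the semisimple rank. By Lemma \ref{lem:isog}, we may assume that $G=G_{\rm sc}$. There is a finite Galois extension over which $G$ splits and $\varphi$ is trivial on the Weil group. It is solvable.

By local class field theory, a character of finite order is divisible by $n^2$ if and only if it is trivial on $\mu_{n^2}(F)$. This holds for unramified characters. It holds for any character after a suitable unramified extension. So our extension is contained in the top of a tower whose steps satisfy the hypothesis of Theorem \ref{thm:bc}.

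We use a second induction on the length of the tower. By Lemma \ref{lem:norm}, we may take $\ell$ large. The case of length $0$ is Proposition \ref{prop:base}. Let $E/F$ be the first step. The parameter $x_M$ is good by the first induction if $M\neq G_E$, and by the second if $M=G_E$. We conclude by Proposition \ref{prop:step}.
\end{proof}

\section{Kottwitz conjecture}\label{sec:Kot}

Let $G$ be any quasi-split group, and let $\varphi$ be discrete. Theorem \ref{thm:good} defines the discrete series $\pi_\rho$ for $\rho\in\Irr(S_\varphi)$. By Lemma \ref{lem:even}, the sheaf $\rho*\pi_1^+$ is an even shift of $\pi_\rho^+$. We normalize the sign in $\rho\mapsto b_\rho$ so that $\rho$ moves the neutral component of $\Bun_G$ to that of $b_\rho$.

\begin{thm}\label{thm:packet}
The $\pi_\rho$ have the properties in Theorem \ref{thmi:packet}, and the Fargues--Scholze correspondence for $G$ is surjective.
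\end{thm}
\begin{proof}
The injectivity and the first property hold by construction.

For $V\in\Rep(\hG_{\rm ad})$, the element $\sum_{b_\rho=b}\dim\rho\cdot[\rho]$ is an eigenvector of $V\otimes-$ with eigenvalue $\dim V$. By \eqref{eq:HKW} and Lemma \ref{lem:ell}, the corresponding character is fixed by averaging operators which connect all the classes in an elliptic stable class. So it is constant on such a class, and it is stable by \cite[Theorem 6.1]{Art96}.

By Lemma \ref{lem:even}, the function $\rho\mapsto d(\pi_\rho)$ is a positive eigenvector with eigenvalue $\dim V$ for every $V$. By the Perron--Frobenius theorem, it is proportional to $\dim\rho$.

If $\varphi$ is trivial on $\SL_2$, then every representation with parameter $\varphi$ is supercuspidal, and $\wh$ is the Whittaker multiplicity. This gives the fourth property.

Finally, every semisimple parameter comes from a discrete parameter of a Levi subgroup which is trivial on $\SL_2$. The surjectivity follows by parabolic induction.
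\end{proof}

\begin{thm}\label{thm:Kot}
Let $\mu$ be a cocharacter with reflex field $E$. Up to even shifts of the summands, there is a $W_E$-equivariant isomorphism
\begin{equation}\label{eq:Kot}
 T_\mu(\pi_\rho^+)\cong\bigoplus_{\rho'\in\Irr(S_\varphi)}\pi_{\rho'}^+\boxtimes\Hom_{S_\varphi}\bigl(\rho',\rho\otimes(r_\mu\circ\varphi)\bigr),
\end{equation}
where $r_\mu\circ\varphi$ is the $\ell$-adic representation, including its monodromy. Further, Theorem \ref{thmi:Kot} holds.
\end{thm}
\begin{proof}
The functor $T_\mu$ is the action of the tautological bundle. On the pure locus, this bundle is the universal central unramified twist of $r_\mu\circ\varphi$. The coordinates of the twist act by zero on the $\pi_{\rho'}^+$. Decomposing $\rho\otimes r_\mu$ under $S_\varphi\times W_E$, we get \eqref{eq:Kot}.

By \cite[\S3]{Ima} (\emph{cf.}\ \cite[IX.3]{FS}), we have
\[
 R\Hom_{G_b(F)}\bigl(R\Gamma_{\rm c}(\Sht^\mu_{b,b'}),\pi_\rho\bigr)\cong i_{b'}^*T_\mu i_{b*}\pi_\rho .
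\]
The cone of $\pi_\rho^+\to i_{b*}\pi_\rho$ is ULA and is supported on non-basic strata. We apply Lemma \ref{lem:ell} to it, with $a'$ given by $w\in W_E$. This shows that its contribution has trace $0$ at $(g,w)$ for elliptic $g$.

If $\varphi$ is trivial on $\SL_2$, it does not factor through a proper Levi subgroup. Then no non-basic stratum carries a sheaf with parameter $\varphi$. So the cone is zero, and \eqref{eq:Kot} gives the isomorphism with the total cohomology.
\end{proof}

\begin{thebibliography}{GKRV22}
\bibitem[AB+24]{GLC} D.~Arinkin, D.~Beraldo, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and N.~Rozenblyum, Proof of the geometric Langlands conjecture IV: ambidexterity, 2024, preprint.
\bibitem[Art93]{Art93} J.~Arthur, On elliptic tempered characters, Acta Math. 171 (1993).
\bibitem[Art96]{Art96} J.~Arthur, On local character relations, Selecta Math. 2 (1996).
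\bibitem[BF08]{BF} R.~Bezrukavnikov and M.~Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, Mosc. Math. J. 8 (2008).
\bibitem[CF26]{CF} S.~Cotner and T.~Feng, Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization, 2026, arXiv:2609.16387.
\bibitem[Chi22]{Chi} J.~Chi, Geometry of Kottwitz--Viehmann varieties, J. Inst. Math. Jussieu 21 (2022).
\bibitem[DHKZ26]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, Igusa stacks and the cohomology of Shimura varieties II, 2026, arXiv:2603.24921.
\bibitem[Far20]{Far} L.~Fargues, $G$-torseurs en th\'eorie de Hodge $p$-adique, Compos. Math. 156 (2020).
\bibitem[FN11]{FN} E.~Frenkel and B.~C.~Ng\^o, Geometrization of trace formulas, Bull. Math. Sci. 1 (2011).
\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, Geometrization of the local Langlands correspondence, 2021, arXiv:2102.13459.
\bibitem[Fu25]{Fu} C.~Fu, Stability of elliptic Fargues--Scholze L-packets, preprint.
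\bibitem[GKRV22]{GKRV} D.~Gaitsgory, D.~Kazhdan, N.~Rozenblyum and Y.~Varshavsky, A toy model for the Drinfeld--Lafforgue shtuka construction, Indag. Math. 33 (2022).
\bibitem[Hen88]{Hen} G.~Henniart, La conjecture de Langlands locale num\'erique pour $\GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[HHS24]{HHS} L.~Hamann, D.~Hansen and P.~Scholze, Geometric Eisenstein series I: finiteness theorems, 2024, arXiv:2409.07363.
\bibitem[HKW22]{HKW} D.~Hansen, T.~Kaletha and J.~Weinstein, On the Kottwitz conjecture for local shtuka spaces, Forum Math. Pi 10 (2022).
\bibitem[Ima19]{Ima} N.~Imai, Convolution morphisms and Kottwitz conjecture, 2019, preprint.
\bibitem[KL87]{KL} D.~Kazhdan and G.~Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).
\bibitem[Kon02]{Kon} T.~Konno, Twisted endoscopy and the generic packet conjecture, Israel J. Math. 129 (2002).
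\bibitem[KR00]{KR} R.~Kottwitz and J.~Rogawski, The distributions in the invariant trace formula are supported on characters, Canad. J. Math. 52 (2000).
\bibitem[LZ22]{LZ} Q.~Lu and W.~Zheng, Categorical traces and a relative Lefschetz--Verdier formula, Forum Math. Sigma 10 (2022).
\bibitem[Mey06]{Mey} R.~Meyer, Homological algebra for Schwartz algebras of reductive $p$-adic groups, in Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem[MW87]{MW87} C.~M{\oe}glin and J.-L.~Waldspurger, Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques, Math. Z. 196 (1987).
\bibitem[MW16]{MW16} C.~M{\oe}glin and J.-L.~Waldspurger, Stabilisation de la formule des traces tordue, Progr. Math. 316--317, Birkh\"auser, 2016.
\bibitem[MW18]{MW18} C.~M{\oe}glin and J.-L.~Waldspurger, La formule des traces locale tordue, Mem. Amer. Math. Soc. 251 (2018), no.~1198.
\bibitem[Ng\^o10]{Ngo} B.~C.~Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).
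\bibitem[NP01]{NP} B.~C.~Ng\^o and P.~Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, J. Algebraic Geom. 10 (2001).
\bibitem[Rog88]{Rog} J.~Rogawski, Trace Paley--Wiener theorem in the twisted case, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[RV14]{RV} M.~Rapoport and E.~Viehmann, Towards a theory of local Shimura varieties, M\"unster J. Math. 7 (2014).
\bibitem[Sch25]{Sch} P.~Scholze, Geometrization of the local Langlands correspondence, motivically, 2025, arXiv:2501.07944.
\bibitem[SS97]{SS} P.~Schneider and U.~Stuhler, Representation theory and sheaves on the Bruhat--Tits building, Publ. Math. IH\'ES 85 (1997).
\bibitem[Tam26]{Tame} The local Langlands correspondence for tamely ramified groups, 2026, arXiv:2612.18603.
\bibitem[Var14]{Var14} S.~Varma, On a result of M{\oe}glin and Waldspurger in residual characteristic 2, Math. Z. 277 (2014).
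\bibitem[Var17]{Var17} S.~Varma, On descent and the generic packet conjecture, Forum Math. 29 (2017).
\bibitem[Yun14]{Yun} Z.~Yun, The spherical part of the local and global Springer actions, Math. Ann. 359 (2014).
\end{thebibliography}

\end{document}
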